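\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{result}{Result}
\renewcommand{\theresult}{\Alph{result}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\DeclareMathOperator{\Capa}{cap}

\begin{document}

\title[Infinite loops in uniform even subgraphs]{Infinite loops in uniform even subgraphs:\\ a transience criterion}
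\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform even subgraph of every transient graph almost surely has an infinite component, which answers a question of Hansen and Klausen. It even has an infinite loop after its edges are paired uniformly at each vertex. As an application, the loop $O(1)$ model and the random current on $\Z^d$, $d\geq3$, have infinitely many infinite loops at every temperature below the critical one. The proof rests on an exact identity which, on any finite graph, bounds the expected number of strands between boundary sets from below by a universal multiple of the effective conductance.
\end{abstract}

\maketitle

\section{Introduction}

Many models of statistical mechanics can be rewritten as gases of interacting loops. In dimension three and higher, such a gas is expected to have a phase with infinite loops, which behave at large scales like random walks \cite{NCSOS,BU}. Finding an infinite loop is in general much harder than finding an infinite cluster. Adding edges can close a loop as easily as it can prolong it, so the monotonicity arguments of percolation theory do not apply.

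Long loops have been obtained by reflection positivity for the spin $O(N)$ model with $N\geq 2$ and for related systems \cite{QT}. For the interchange process on $\Z^d$ at large times, infinite cycles were found in \cite{ES} for $d\geq5$ and recently in \cite{Kli} for $d\geq3$. These results concern low temperatures.

The case $N=1$ is the Ising model. Its two loop expansions, the loop $O(1)$ model and the random current, can both be sampled by choosing a uniform even subgraph of a random graph \cite{GJ,LW}. Duminil-Copin asked whether the random current on $\Z^d$ has an infinite cluster in the whole ordered phase \cite[Question~1]{DC}. For the loop $O(1)$ model on $\Z^2$, this was shown in \cite{GMM}. For $d\geq3$, Hansen, Kj{\ae}r and Klausen \cite{HKK} proved percolation at low temperature and the absence of exponential decay in the whole ordered phase. With this problem in view, Hansen and Klausen asked whether the uniform even subgraph of every unimodular transient graph almost surely has an infinite component \cite[Question~3.3]{HK}.

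On a graph of degree three, the components of an even subgraph are self-avoiding loops. The last question therefore contains the existence of infinite loops on trivalent lattices in three dimensions. On planar trivalent graphs, the loops are the interfaces of site percolation with parameter $1/2$ on the dual triangulation. In this setting Li \cite{Li} recently proved Benjamini's conjecture that transient triangulations of bounded degree percolate at $1/2$.

Here we give a positive answer to the question of Hansen and Klausen. We need neither unimodularity nor a bound on the degrees, and we obtain infinite \emph{loops} at every degree, not only infinite components.

We follow a strand of the even subgraph and sum an electrical flow along it, but only at the vertices from which the boundary can still be reached without using the strand. The correlation of this sum with the displacement of the strand can be computed exactly. This step uses the grouping of configurations into triples from the proof of Cardy's formula by Khristoforov and Smirnov \cite{KS}, which goes back to \cite{Smi}. The main step is to bound the second moment of the sum. For planar graphs, a bound of this type follows from an orthogonality relation proved in \cite[Proposition~2.1]{Li}, where it is credited to earlier work. That relation uses the fact that three disjoint paths between two points of the sphere reverse cyclic order. We take from it the idea of expanding a second moment over such triples of paths. Our observation is that planarity is not needed: if the flow along a loop and the flow escaping from it are squared and added with suitable weights, then all off-diagonal terms cancel, on any graph.

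\subsection{Main results}

A subgraph is even if all its degrees are even. The even subgraphs of a locally finite graph $G$ form a compact group under symmetric difference, and the uniform even subgraph of $G$ is a sample from its Haar measure. We pair the edges of this subgraph uniformly and independently at each vertex, which decomposes it into finite and bi-infinite loops.

\begin{result}\label{resA}
Let $G$ be connected, locally finite and transient. Almost surely, the uniform even subgraph of $G$ has an infinite loop, and hence an infinite component. If $G$ has one end, there are infinitely many infinite loops. For every finite connected set $S$ of vertices,
\[
\E\big[\text{number of infinite loops visiting } S\big]\ \geq\ \frac{\Capa(S)}{144}-\frac14 .
\]
\end{result}

\noindent This is proved as Proposition~\ref{p.cap} and Theorem~\ref{t.main}. It follows from a lower bound in the form of Ohm's law, Theorem~\ref{t.ohm}, which holds on every finite graph.

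Two comments are in order.
\begin{itemize}
\item The Haar measure is called the wired uniform even subgraph in \cite{ARS}. The free version coincides with it on one-ended graphs. In general Result~\ref{resA} fails for the free version, which is empty on a tree.
\item On a trivalent graph there is no choice of pairing. Thus on every connected periodic trivalent lattice of dimension at least three, such as the Laves graph or the hyperhoneycomb lattice, the uniform even subgraph has infinitely many components that are bi-infinite self-avoiding paths.
\end{itemize}

Since Result~\ref{resA} asks for no regularity, it can be applied to an infinite cluster of the FK--Ising model. Let $\beta_c$ be the critical inverse temperature of the Ising model on $\Z^d$. We view a current $\mathbf n$ as a graph with $\mathbf n_e$ parallel copies of each edge $e$.

\begin{result}\label{resB}
Let $d\geq 3$, and pair uniformly the edges of the loop $O(1)$ model, or of the single sourceless random current, on $\Z^d$. Almost surely, there are infinitely many infinite loops if $\beta>\beta_c$, and all loops are finite if $\beta\leq\beta_c$.
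\end{result}

\noindent See Theorem~\ref{t.ising} for the precise statement. Since a loop lies in a cluster, it includes the percolation statement asked for in \cite{DC}. The main input about the ordered phase is the coarse graining of Pisztora \cite{Pis} and Bodineau \cite{Bod}. We do not study the large-scale shape of the infinite loops.

\subsection{Outline}

Sections~\ref{s.prelim}--\ref{s.infinite} deal with general graphs, and Section~\ref{s.ising} with the Ising model.

Section~\ref{s.prelim} fixes the notation. Section~\ref{s.identities} contains the core of the argument, which consists of two exact identities on finite graphs of degree at most three.

In Section~\ref{s.ohm}, we combine these identities into a comparison with electrical networks. We then remove the restriction on the degrees by replacing each vertex by a random trivalent graph.

In Section~\ref{s.infinite}, we pass to infinite graphs and prove Result~\ref{resA}. In Section~\ref{s.ising}, we express both expansions of the Ising model as uniform even subgraphs and deduce Result~\ref{resB}.

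\section{Preliminaries}\label{s.prelim}

\subsection{Definitions}

\subsubsection{Graphs}
All graphs are countable and locally finite. They may have parallel edges but have no self-loops. Paths and cycles are self-avoiding. We identify a subgraph with its set of edges, and $G\setminus F$ is obtained from $G$ by deleting the edges of $F$ and keeping all vertices. The set $\partial\xi$ of \textbf{sources} of a subgraph $\xi$ consists of the vertices of odd degree in $\xi$. The symmetric difference is denoted by $\triangle$.

\subsubsection{Uniform even subgraphs}
Let $B$ be a set of vertices of $G$, called the \textbf{boundary}. We take $B=\emptyset$ whenever $G$ is infinite. The set
\[
\Omega(G,B)=\{\eta\subseteq G:\ \partial\eta\subseteq B\}
\]
is a compact abelian group under $\triangle$. We let $\eta$ be distributed according to its Haar probability measure $\P_{G,B}$. We drop $B$ from the notation when it is empty, and drop both subscripts when they are clear. We often use that a continuous surjective homomorphism preserves Haar measure. In particular, $\P(e\in\eta)\in\{0,\frac12\}$ for every edge $e$.

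\subsubsection{Loops and strands}
Given $\eta$, choose independently for each vertex $v\notin B$ a uniform partition into pairs of the edges of $\eta$ at $v$. We call this the \textbf{uniform pairing} and include it in $\P_{G,B}$. Following paired edges decomposes $\eta$ into trails. Closed trails are \textbf{finite loops}, bi-infinite trails are \textbf{infinite loops}, and trails with both ends in $B$ are \textbf{strands}.

Let $\Str$ be the set of strands. We orient each strand $\gamma$ arbitrarily, from $\gamma^-\in B$ to $\gamma^+\in B$. For $f:B\to\R$, we write $\Delta f(\gamma)=f(\gamma^+)-f(\gamma^-)$.

\subsubsection{Electrical quantities}
Let $G$ be finite. A \textbf{flow} on $(G,B)$ assigns a real number $\theta(v,e)$ to each edge $e$ and each endpoint $v$ of $e$, in such a way that the two numbers on an edge are opposite and $\sum_{e\ni v}\theta(v,e)=0$ for all $v\notin B$. Its \textbf{energy} $\En(\theta)$ is the sum of $\theta(v,e)^2$ over the edges, each counted once. For $b\in B$ and $f:B\to\R$, set
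\[
\theta_b=-\sum_{e\ni b}\theta(b,e),\qquad \langle\theta,f\rangle=\sum_{b\in B}\theta_bf(b).
\]
Let $\Di(f)$ be the minimum of $\sum_{e=vv'}(\varphi(v)-\varphi(v'))^2$ over all extensions $\varphi$ of $f$ to the vertices of $G$. If $\varphi$ is a minimizer, then $\theta(v,vv')=\varphi(v')-\varphi(v)$ is a flow, and summation by parts gives
\begin{equation}\label{e.harmonic}
\langle\theta,f\rangle=\En(\theta)=\Di(f).
\end{equation}

Now let $G$ be infinite and connected. The \textbf{capacity} $\Capa(S)$ of a finite set $S$ is the infimum of $\sum_{e=vv'}(\varphi(v)-\varphi(v'))^2$ over finitely supported $\varphi$ equal to $1$ on $S$. The graph is \textbf{transient} if simple random walk on it is transient. Equivalently, nonempty finite sets have positive capacity; equivalently, there is a unit flow of finite energy from a vertex to infinity. See \cite[Chapter~2]{LP}.

\subsection{Two elementary facts}

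\begin{lemma}\label{l.extend}
Let $A$ be a finite set of vertices of a connected graph $W$. If $|A|$ is even, then $A=\partial\xi$ for some finite $\xi\subseteq W$. If $W$ is infinite, then $A=\partial\xi$ for some $\xi\subseteq W$, whatever the parity of $|A|$.
\end{lemma}

\begin{proof}
In the first case, take the symmetric difference of paths joining the points of $A$ in pairs. In the second, take the symmetric difference of one infinite path from each point of $A$.
\end{proof}

\begin{lemma}\label{l.transient}
Let $G$ be connected and transient. Then $\Capa(S)$ is unbounded over finite connected sets $S$. Moreover, $G\setminus F$ has a transient component for every finite set $F$ of edges.
\end{lemma}

\begin{proof}
Let $\theta$ be a unit flow of finite energy from $x$ to infinity. If $x\in S$ and $\varphi$ is finitely supported and equal to $1$ on $S$, then $\sum_{e=vv'}\theta(v,e)(\varphi(v)-\varphi(v'))=1$. Edges inside $S$ do not contribute. By the Cauchy--Schwarz inequality, $1/\Capa(S)$ is at most the energy of $\theta$ on the other edges, which tends to $0$ as $S$ exhausts $G$.

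For the second claim, let $S$ consist of $x$ and the endpoints of the edges of $F$. If no component of $G\setminus F$ were transient, we could choose on each of these finitely many components a finitely supported function, equal to $1$ on $S$, with arbitrarily small energy. This would give $\Capa(S)=0$.
\end{proof}

\section{Identities on subcubic networks}\label{s.identities}

\subsection{More definitions}

A \textbf{subcubic network} is a finite graph $\Gamma$ of degree at most three, with a boundary $B$ that consists of vertices of degree one and meets every component. In this section we fix such a network and a flow $\theta$ on it, and write $\Omega=\Omega(\Gamma,B)$.

The nontrivial components of $\eta\in\Omega$ are cycles and paths between two boundary vertices. The paths are the strands. We denote their union by $U=U(\eta)$, and the set of cycles by $\Cyc$. The \textbf{weight} of a subgraph $F$ is
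\[
w(F)=\P(\eta\cap F=\emptyset).
\]
If $\gamma$ is a cycle or a path between two boundary vertices, the bijection $\eta\mapsto\eta\triangle\gamma$ shows that
\begin{equation}\label{e.component}
\P(\gamma\text{ is a component of }\eta)=\P(\gamma\subseteq\eta)=w(\gamma).
\end{equation}

Fix an orientation of each such $\gamma$, and let $V_3(\gamma)$ be the set of its vertices that have degree three in $\Gamma$. At $t\in V_3(\gamma)$ there is an incoming edge $e_{\rm in}$, an outgoing edge $e_{\rm out}$, and an edge $e_{\rm off}\notin\gamma$. The \textbf{tangential} and \textbf{normal} parts of the flow at $t$ are
\[
\tau_\gamma(t)=\theta(t,e_{\rm out})-\theta(t,e_{\rm in}),\qquad \nu_\gamma(t)=\theta(t,e_{\rm off}).
\]
For a path $\gamma$ between boundary vertices, the \textbf{exposed flow} is
\[
T(\gamma)=\sum_{t\in V_3(\gamma)}\tau_\gamma(t)\,\one\{t\leftrightarrow B\text{ in }\Gamma\setminus\gamma\},
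\]
where $\leftrightarrow$ denotes connection by a path. Finally, we write $t\approx_F u$ if, in $\Gamma\setminus F$, either $t\leftrightarrow u$, or both $t\leftrightarrow B$ and $u\leftrightarrow B$. This is an equivalence relation.

We will use twice that, for $a,c\in\R^3$ with $a_1+a_2+a_3=0$,
\begin{equation}\label{e.algebra}
\sum_{i<j}(a_i-a_j)(c_i-c_j)=3\sum_ia_ic_i .
\end{equation}

\subsection{Expanding connections into paths}

The next lemma replaces the indicator of a connection by a sum over paths.

\begin{lemma}\label{l.paths}
Let $F\subseteq\Gamma$, and let $t,u\notin B$ be distinct vertices of degree one in $\Gamma\setminus F$. Then
\begin{align}
w(F)\,\one\{t\leftrightarrow B\text{ in }\Gamma\setminus F\}&=\sum_{p:\,t\to B}w(F\cup p),\label{e.one}\\
w(F)\,\one\{t\approx_Fu\}&=\sum_{p:\,t\to u}w(F\cup p)+\sum_{\substack{p:\,t\to B\\ q:\,u\to B}}w(F\cup p\cup q),\label{e.two}
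\end{align}
and
\begin{equation}\label{e.three}
\P\big(\eta\cap F=\emptyset,\ t\leftrightarrow u\text{ in }\Gamma\setminus(F\cup U)\big)=\sum_{p:\,t\to u}w(F\cup p).
\end{equation}
The sums are over paths in $\Gamma\setminus F$, and $p,q$ are vertex-disjoint. In~\eqref{e.one}, no vertex $u$ is needed.
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of $\xi\subseteq\Gamma\setminus F$ with $\partial\xi\setminus B=\{t,u\}$. It is nonempty exactly when $t\approx_Fu$, and it is then a coset of the group $\{\eta\in\Omega:\eta\cap F=\emptyset\}$. Hence the left side of~\eqref{e.two} equals $|\Xi|/|\Omega|$.

Every $\xi\in\Xi$ has degree at most two, and degree one at $t$ and $u$. So the components of $t$ and $u$ in $\xi$ form either one path from $t$ to $u$, or two vertex-disjoint paths to $B$. Deleting them leaves an element of $\Omega$ that avoids the edges of $F$ and of these paths. Conversely, such an element of $\Omega$ is vertex-disjoint from the paths: an inner vertex of a path has at most one further edge, and an endpoint has none in $\Gamma\setminus F$. Adding the paths back therefore gives an element of $\Xi$ having them as components. This proves~\eqref{e.two}. The same argument with one source proves~\eqref{e.one}.

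For~\eqref{e.three}, fix a union $U_0\subseteq\Gamma\setminus F$ of vertex-disjoint paths between boundary vertices. Deleting $U_0$ identifies the configurations $\eta$ such that $\eta\cap F=\emptyset$ and $U(\eta)=U_0$ with the subgraphs of $\Gamma\setminus(F\cup U_0)$ without sources. Similarly, consider those $\xi\in\Xi$ in which $t\leftrightarrow u$ and the components meeting $B$ have union $U_0$. They are identified with the subgraphs of $\Gamma\setminus(F\cup U_0)$ whose set of sources is exactly $\{t,u\}$. The second family has the same size as the first if $t\leftrightarrow u$ in $\Gamma\setminus(F\cup U_0)$, and is empty otherwise. Summing over $U_0$, the left side of~\eqref{e.three} equals $|\{\xi\in\Xi:t\leftrightarrow u\text{ in }\xi\}|/|\Omega|$. By the previous paragraph, this is the right side.
\end{proof}

\subsection{The linear identity}

We first compute the correlation between the exposed flow and the displacement of a strand. The local step~\eqref{e.local} is the argument of \cite{KS}.

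\begin{proposition}\label{p.linear}
For every $f:B\to\R$,
\[
\langle\theta,f\rangle=\E\sum_{\gamma\in\Str}\Big(\frac13T(\gamma)+\theta_{\gamma^+}-\theta_{\gamma^-}\Big)\Delta f(\gamma).
\]
\end{proposition}

\begin{proof}
Subdivide every edge $e$ by a midpoint $m_e$. For a vertex $x\notin B$ of the subdivided graph, let $\Omega_x$ be the set of its subgraphs $\xi$ with $\partial\xi\setminus B=\{x\}$. Since $x\leftrightarrow B$, we have $|\Omega_x|=|\Omega|$. In $\xi\in\Omega_{m_e}$, the component of $m_e$ is a path ending at a vertex $b(\xi)\in B$. Define
\[
h(e)=\frac1{|\Omega|}\sum_{\xi\in\Omega_{m_e}}f(b(\xi)).
\]

\textit{Step 1: inner vertices.}
Let $v\notin B$ be a vertex of $\Gamma$, with edges $e_i$, and put $a_i=\theta(v,e_i)$. A \textbf{tripod} at $v$ is a union $Y$ of three paths from $v$ to $B$ that meet only at $v$. Let $f_i(Y)$ be the value of $f$ at the end of the path starting with $e_i$. We claim that
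\begin{equation}\label{e.local}
\sum_ia_ih(e_i)=\sum_{Y\text{ tripod at }v}w(Y)\sum_ia_if_i(Y).
\end{equation}
Changing the state of the half-edge from $v$ to $m_{e_i}$ is a bijection $\xi\mapsto\xi_i$ from $\Omega_v$ to $\Omega_{m_{e_i}}$. The left side of~\eqref{e.local} is thus the average over $\xi\in\Omega_v$ of $\sum_ia_if(b(\xi_i))$. The component of $v$ in $\xi$ is a path to $B$, or such a path together with a cycle through $v$, or a tripod. In the first two cases $b(\xi_i)$ is the end of that path for every $i$, so the sum vanishes because $\sum_ia_i=0$. If the component is a tripod $Y$, then $f(b(\xi_i))=f_i(Y)$. There are $w(Y)|\Omega|$ configurations with component $Y$, and~\eqref{e.local} follows.

\textit{Step 2: the exposed flow.}
By~\eqref{e.component} and~\eqref{e.one}, a vertex $v$ of degree three contributes
\[
\sum_{\gamma\ni v}\ \sum_{p:\,v\to B}w(\gamma\cup p)\,\tau_\gamma(v)\,\Delta f(\gamma)
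\]
to $\E\sum_{\Str}T(\gamma)\Delta f(\gamma)$. Here $\gamma$ ranges over paths between boundary vertices, and $p\subseteq\Gamma\setminus\gamma$. The union $\gamma\cup p$ is a tripod $Y$ at $v$, and $\gamma$ can be any two of its three legs. The contribution is therefore
\[
\sum_Yw(Y)\sum_{i<j}(a_i-a_j)\big(f_i(Y)-f_j(Y)\big).
\]
By~\eqref{e.algebra}, this is three times the quantity in~\eqref{e.local}. At vertices of smaller degree there are no tripods, and~\eqref{e.local} vanishes. Write $e_b$ for the edge at $b\in B$. The sum of $\theta(v,e)h(e)$ over all incident pairs $(v,e)$ is zero by antisymmetry, so
\begin{equation}\label{e.step2}
\frac13\,\E\sum_{\gamma\in\Str}T(\gamma)\Delta f(\gamma)=\sum_{v\notin B}\sum_{e\ni v}\theta(v,e)h(e)=\sum_{b\in B}\theta_bh(e_b).
\end{equation}

\textit{Step 3: boundary vertices.}
Changing the state of the half-edge at $b$ is a bijection from $\Omega$ to $\Omega_{m_{e_b}}$. The resulting path from $m_{e_b}$ ends at $b$ if $e_b\notin\eta$. Otherwise, it ends at the other end of the strand of $\eta$ at $b$. Therefore
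\[
\sum_{b\in B}\theta_b\big(h(e_b)-f(b)\big)=\E\sum_{\gamma\in\Str}(\theta_{\gamma^-}-\theta_{\gamma^+})\Delta f(\gamma).
\]
Subtracting this from~\eqref{e.step2} completes the proof.
\end{proof}

\subsection{The quadratic identity}

Define the random variables
\begin{align*}
Q_1&=\sum_{\gamma\in\Str}\ \sum_{t,u\in V_3(\gamma)}\one\{t\approx_\gamma u\}\,\big(\tau_\gamma(t)\tau_\gamma(u)+9\,\nu_\gamma(t)\nu_\gamma(u)\big),\\
Q_2&=4\sum_{\gamma\in\Cyc}\ \sum_{t,u\in V_3(\gamma)}\one\{t\approx_\gamma u\}\,\tau_\gamma(t)\tau_\gamma(u),\\
Q_3&=12\sum_{\gamma\in\Cyc}\ \sum_{t,u\in V_3(\gamma)}\one\{t\leftrightarrow u\text{ in }\Gamma\setminus(\gamma\cup U)\}\,\nu_\gamma(t)\nu_\gamma(u).
\end{align*}
They do not depend on the orientations. Each indicator is that of an equivalence relation, so grouping the vertices into classes writes each $Q_i$ as a sum of squares. The vertices appearing in $T(\gamma)$, if there are any, form one class of $\approx_\gamma$ in $V_3(\gamma)$. Consequently,
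\begin{equation}\label{e.positive}
Q_1\geq\sum_{\gamma\in\Str}T(\gamma)^2,\qquad Q_2\geq0,\qquad Q_3\geq0 .
\end{equation}

\begin{proposition}\label{p.quadratic}
For any two distinct vertices $t,u$ of degree three, the terms indexed by $(t,u)$ in $Q_1+Q_2+Q_3$ have total expectation zero.
\end{proposition}

\begin{proof}
We write each expectation as a sum over deterministic paths or cycles $\gamma$ through $t$ and $u$, and expand the indicator by Lemma~\ref{l.paths} with $F=\gamma$. For $Q_1$ and $Q_2$, we use~\eqref{e.component} and~\eqref{e.two}. For $Q_3$, we use~\eqref{e.three}, noting that deleting a cycle from $\eta$ does not change $U$.

Every term obtained in this way carries the weight $w(D)$ of the union $D$ of $\gamma$ and the added paths. Since $\Gamma$ is subcubic, the added paths meet $\gamma$ only at $t$ and $u$. Thus $D$ is a union of paths that are vertex-disjoint except at $t$ and $u$, and it has one of three shapes:
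\begin{itemize}
\item[$(\Theta)$] three paths from $t$ to $u$;
\item[$(\Phi)$] two paths from $t$ to $u$, and one path to $B$ from each of $t$ and $u$;
\item[$(\mathrm H)$] one path from $t$ to $u$, and two paths to $B$ from each of $t$ and $u$.
\end{itemize}
Conversely, fix $D$ of one of these shapes. Each path in $D$ between boundary vertices that visits both $t$ and $u$ gives one term of $Q_1$. Each cycle in $D$ gives one term of $Q_2$. A cycle also gives one term of $Q_3$ if the rest of $D$ is a path from $t$ to $u$, that is, if $D$ has shape $\Theta$. We show that the total coefficient of $w(D)$ is zero.

Label the edges at $t$ by $1,2,3$, and likewise at $u$, so that every path of $D$ from $t$ to $u$ has the same label at both ends. Let $a_i$ and $c_i$ be the values of $\theta(t,\cdot)$ and $\theta(u,\cdot)$ on the edges labelled $i$. Then $\sum_i a_i=\sum_i c_i=0$.

\textit{Shape $\Theta$.}
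There are three cycles, one for each pair $\{i,j\}$. Such a cycle leaves $t$ and enters $u$ by the label $i$, then leaves $u$ and enters $t$ by the label $j$. It omits the remaining label $k$ at both vertices. The coefficients from $Q_2$ and $Q_3$ add up to
\[
-4\sum_{i<j}(a_i-a_j)(c_i-c_j)+12\sum_ka_kc_k,
\]
which is zero by~\eqref{e.algebra}.

\textit{Shape $\Phi$.}
Let the label $3$ lead to $B$ at both vertices. The unique cycle gives $-4(a_1-a_2)(c_1-c_2)$ through $Q_2$. There are two paths between boundary vertices, according to the label $i\in\{1,2\}$ used from $t$ to $u$. Through $Q_1$ they give
\[
-\sum_{i=1}^2(a_i-a_3)(c_i-c_3)+9(a_1c_1+a_2c_2).
\]
Substituting $a_3=-a_1-a_2$ and $c_3=-c_1-c_2$, this becomes
\[
-\big(5a_1c_1+5a_2c_2+4a_1c_2+4a_2c_1\big)+9(a_1c_1+a_2c_2)=4(a_1-a_2)(c_1-c_2).
\]
The total is zero.

\textit{Shape $\mathrm H$.}
Let the label $3$ join $t$ to $u$. There is no cycle. There are four paths between boundary vertices through $t$ and $u$, entering $t$ by $i\in\{1,2\}$ and leaving $u$ by $j\in\{1,2\}$. They give
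\[
\sum_{i,j=1}^2(a_3-a_i)(c_j-c_3)+9(a_1+a_2)(c_1+c_2)=(3a_3)(-3c_3)+9a_3c_3=0.\qedhere
\]
\end{proof}

\begin{corollary}\label{c.variance}
We have $\E\sum_{\gamma\in\Str}T(\gamma)^2\leq16\,\En(\theta)$.
\end{corollary}

\begin{proof}
By~\eqref{e.positive} and Proposition~\ref{p.quadratic}, it suffices to bound the terms with $t=u$ in $Q_1+Q_2+Q_3$. A vertex $t$ lies on at most one strand or cycle $\gamma$. Its term is $\tau_\gamma(t)^2+9\nu_\gamma(t)^2$ in the first case, and $4\tau_\gamma(t)^2+12\nu_\gamma(t)^2$ in the second. Since the three values of $\theta(t,\cdot)$ sum to zero,
\[
\tau_\gamma(t)^2+3\nu_\gamma(t)^2=2\sum_{e\ni t}\theta(t,e)^2 .
\]
The term is thus at most $8\sum_{e\ni t}\theta(t,e)^2$. Summing over $t$ counts each edge at most twice.
\end{proof}

\section{Comparison with electrical networks}\label{s.ohm}

\subsection{Subcubic networks}

The two identities combine as follows.

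\begin{lemma}\label{l.ohm}
For every flow $\theta$ on a subcubic network and every $f:B\to\R$,
\[
\langle\theta,f\rangle^2\leq8\,\En(\theta)\ \E\sum_{\gamma\in\Str}\Delta f(\gamma)^2 .
\]
\end{lemma}

\begin{proof}
A boundary vertex is an end of a strand with probability at most $\frac12$. Hence
\[
\E\sum_{\gamma\in\Str}(\theta_{\gamma^+}-\theta_{\gamma^-})^2\leq\sum_{b\in B}\theta_b^2\leq2\En(\theta).
\]
Apply the Cauchy--Schwarz inequality in Proposition~\ref{p.linear}, and use this bound together with Corollary~\ref{c.variance}. The resulting constant is $(\frac43+\sqrt2)^2<8$.
\end{proof}

\subsection{Resolving vertices of large degree}

Let $G$ be a finite connected graph with nonempty boundary $B$. We associate with it a random subcubic network, which reproduces the uniform pairing and increases energies by a bounded factor only.

For $k\geq4$, define a graph $W_k$ as follows. For each $i\in\{1,\dots,k\}$, build a rooted binary tree whose nodes are subsets of $\{1,\dots,k\}\setminus\{i\}$. Its root $r_i$ is the whole set, and a node $J$ with $|J|\geq2$ has two children that partition $J$ into sets of sizes $\lceil|J|/2\rceil$ and $\lfloor|J|/2\rfloor$. Take these $k$ trees disjoint. Then, for all $i\neq j$, identify the leaf $\{j\}$ of the $i$-th tree with the leaf $\{i\}$ of the $j$-th tree. The graph $W_k$ is connected and subcubic, and each root has degree two.

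Replace every vertex $v\notin B$ of degree $k\geq4$ by a copy of $W_k$. Attach the $k$ edges at $v$ to the $k$ roots by a uniform random bijection, independently for different $v$. Split every $b\in B$ into one boundary vertex for each edge at $b$. We call the resulting subcubic network $(\Gamma,\tilde B)$ the \textbf{resolution} of $(G,B)$. A function $f$ on $B$ induces a function $\tilde f$ on $\tilde B$.

\begin{lemma}\label{l.resolution}
The resolution has the following properties.
\begin{enumerate}
\item Given $\Gamma$, sample $\tilde\eta$ from $\P_{\Gamma,\tilde B}$. The restriction of $\tilde\eta$ to the edges of $G$, with the pairing induced by $\tilde\eta$, has law $\P_{G,B}$.
\item For every flow $\theta$ on $(G,B)$ and every realization of $\Gamma$, there is a flow $\tilde\theta$ on $(\Gamma,\tilde B)$ that agrees with $\theta$ on the edges of $G$ and satisfies $\En(\tilde\theta)\leq9\En(\theta)$.
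\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Part 1.}
By Lemma~\ref{l.extend}, restriction is a surjective homomorphism from $\Omega(\Gamma,\tilde B)$ to $\Omega(G,B)$. So the restriction $\eta$ is uniform for every choice of the bijections, and is therefore independent of them. Given $\eta$ and the bijections, the configurations in the copies of the graphs $W_k$ are independent. The one at $v$ is uniform among those whose set of sources is the set $R_v$ of roots attached to edges of $\eta$, and it joins the points of $R_v$ in pairs. Given $\eta$, the sets $R_v$ and these configurations, the bijections between $R_v$ and the edges of $\eta$ at $v$ are still uniform and independent. Hence so are the induced pairings.

\textit{Part 2.}
Consider one copy of $W_k$, and let $a_i$ be the flow entering it at $r_i$, so that $\sum_ia_i=0$. For each pair $\{i,j\}$, send $(a_i-a_j)/k$ from $r_i$ to $r_j$ through the common leaf of their trees. The total sent from $r_i$ is $\sum_j(a_i-a_j)/k=a_i$, so this extends $\theta$ to a flow.

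In the $i$-th tree, the edge joining a node $J$ to its parent carries $\sum_{j\in J}(a_i-a_j)/k$. The square of this number is at most $|J|k^{-2}\sum_{j\in J}(a_i-a_j)^2$. A child has at most $\frac23$ of the size of its parent, so the sizes of the non-root nodes containing a given $j$ sum to at most $2k$. The energy in this copy is therefore at most
\[
\frac2k\sum_{i,j=1}^k(a_i-a_j)^2=4\sum_{i=1}^ka_i^2 .
\]
Summing over the vertices of $G$, the added energy is at most $8\En(\theta)$.
\end{proof}

\subsection{Ohm's law as a lower bound}

\begin{theorem}\label{t.ohm}
For every finite connected graph $G$ with nonempty boundary $B$ and every $f:B\to\R$,
\[
\E_{G,B}\sum_{\gamma\in\Str}\Delta f(\gamma)^2\ \geq\ \frac1{72}\,\Di(f).
\]
\end{theorem}

\begin{proof}
Take $\theta$ as in~\eqref{e.harmonic}, and extend it by Lemma~\ref{l.resolution}(2). Then $\langle\tilde\theta,\tilde f\rangle=\Di(f)$ and $\En(\tilde\theta)\leq9\Di(f)$. By Lemma~\ref{l.ohm}, the expected sum of $\Delta\tilde f(\gamma)^2$ over the strands of $\tilde\eta$ is at least $\Di(f)/72$ for every realization of $\Gamma$. Average over $\Gamma$ and use Lemma~\ref{l.resolution}(1).
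\end{proof}

On an infinite graph, an even number of edges of $\eta$ leave any finite set. We therefore need a version of the theorem with a parity constraint.

\begin{corollary}\label{c.parity}
Let $G$ be finite and connected, with $B=\{s,o\}$. Let $N$ be the number of strands joining $s$ to $o$. Then
\[
\E_{G,B}[N\mid N\text{ even}]\ \geq\ \frac1{72}\,\Di(\one_{\{s\}})-\frac12 .
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{t.ohm}, $\E N\geq\Di(\one_{\{s\}})/72$. Fix a realization of the resolution, and call a path from a copy of $s$ to a copy of $o$ a crossing. The number $N$ has the parity of the number of copies of $s$ covered by $\tilde\eta$. Taking the symmetric difference with a crossing changes this parity, so $\P(N\text{ even})=\frac12$.

Let $\gamma$ be a crossing with $\P(\gamma\subseteq\tilde\eta,\ N\geq3)>0$. Then there is a crossing $\gamma'$ disjoint from $\gamma$, and the map $\tilde\eta\mapsto\tilde\eta\triangle\gamma'$ shows that
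\[
\P(\gamma\subseteq\tilde\eta,\ N\text{ odd})=\P(\gamma\subseteq\tilde\eta,\ N\text{ even}).
\]
Summing over these $\gamma$ gives $\E[N;\,N\text{ odd},\,N\geq3]\leq\E[N;\,N\text{ even}]$. After averaging over the resolution, we obtain
\[
\E N\leq2\,\E[N;\,N\text{ even}]+\P(N=1)\leq\E[N\mid N\text{ even}]+\tfrac12 .\qedhere
\]
\end{proof}

\section{Existence of infinite loops}\label{s.infinite}

In this section $G$ is infinite and connected. Let $\NN$ be the number of infinite loops, and $\NN(S)$ the number of those that visit a set $S$.

\subsection{Loops through a finite set}

\begin{proposition}\label{p.cap}
For every nonempty finite connected set $S$ of vertices,
\[
\E_G\,\NN(S)\geq\frac{\Capa(S)}{144}-\frac14 .
\]
\end{proposition}

\begin{proof}
Let $\Lambda\supseteq S$ be a finite set whose complement induces only infinite components. Such sets exhaust $G$, since the finite components of the complement can be added to $\Lambda$. Form a finite graph $G'$ by contracting $S$ to a vertex $s$, contracting the complement of $\Lambda$ to a vertex $o$, and erasing self-loops. Define $N$ on $G'$ as in Corollary~\ref{c.parity}.

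Restriction maps $\Omega(G)$ into the subgroup of $\Omega(G',\{s,o\})$ in which $s$ has even degree, that is, in which $N$ is even. It is onto this subgroup, by Lemma~\ref{l.extend} applied in $S$ and in each component of the complement of $\Lambda$. So the restriction of $\eta$, with its pairing in $\Lambda\setminus S$, has law $\P_{G',\{s,o\}}(\,\cdot\mid N\text{ even})$.

Under this identification, $N$ is the number $N_\Lambda$ of edges of $\eta$ leaving $S$ whose loop, followed away from $S$, leaves $\Lambda$ before returning to $S$. On $G'$ we have $\Di(\one_{\{s\}})\geq\Capa(S)$, so
\[
\E_GN_\Lambda\geq\frac{\Capa(S)}{72}-\frac12 .
\]
The variable $N_\Lambda$ is bounded by the number of edges leaving $S$. As $\Lambda$ increases to the whole graph, it decreases to the number of such edges after which the loop never returns to $S$. An infinite loop that visits $S$ does so finitely often, and so provides exactly two such edges. Hence $N_\Lambda\downarrow2\NN(S)$, and we conclude by bounded convergence.
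\end{proof}

\subsection{Proof of Result~\ref{resA}}

\begin{theorem}\label{t.main}
If $G$ is connected, locally finite and transient, then $\NN\geq1$ almost surely under $\P_G$. If in addition $G$ has one end, then $\NN=\infty$ almost surely.
\end{theorem}

\begin{proof}
By Proposition~\ref{p.cap} and Lemma~\ref{l.transient},
\begin{equation}\label{e.mean}
\E_H\,\NN=\infty\quad\text{for every connected transient graph }H.
\end{equation}

Suppose that two paired even subgraphs differ only on edges inside a finite set $S$ and in the pairings at vertices of $S$. They have the same infinite loops avoiding $S$, and the same half-infinite trails leaving $S$ for good. So they have the same value of $\NN$. By Kolmogorov's zero--one law for the pairings, given $\eta$ the variable $\NN$ is almost surely equal to a number $n(\eta)\in\{0,1,\dots,\infty\}$. Moreover, $n(\eta\triangle\zeta)=n(\eta)$ for every finite even subgraph $\zeta$.

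Let $\Omega_0$ be the closure in $\Omega(G)$ of the subgroup of finite even subgraphs. Translations act continuously on $L^1(\Omega_0)$, so a measurable subset of $\Omega_0$ that is invariant under a dense subgroup has Haar measure $0$ or $1$. It follows that $n$ is almost everywhere constant for the Haar measure of $\Omega_0$.

Assume that $\P_G(n=0)>0$. If $n(\eta)=0$, then $\eta$ is an edge-disjoint union of finite loops, and so $\eta\in\Omega_0$. Thus $\P_G(\Omega_0)>0$, and $n=0$ almost everywhere on $\Omega_0$. A closed subgroup of positive measure has finite index and is therefore open. Hence there is a finite set $F$ of edges with $\{\eta:\eta\cap F=\emptyset\}\subseteq\Omega_0$. This event has positive probability, and conditionally on it $\eta$ has law $\P_{G\setminus F}$. So the uniform even subgraph of each component of $G\setminus F$ almost surely has no infinite loop. One of these components is transient by Lemma~\ref{l.transient}, which contradicts~\eqref{e.mean}.

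If $G$ has one end, it is exhausted by finite sets $\Lambda$ with connected complement. The restriction of any $\eta\in\Omega(G)$ to the edges meeting $\Lambda$ has an even number of sources, all outside $\Lambda$. By Lemma~\ref{l.extend}, it extends to a finite even subgraph. Thus $\Omega_0=\Omega(G)$, and $\NN$ is almost surely constant. By~\eqref{e.mean}, the constant is infinite.
\end{proof}

\section{Application to the Ising model}\label{s.ising}

\subsection{Setting}

Fix $d\geq3$ and $\beta>0$. Let $\Lambda_k=[-k,k]^d\cap\Z^d$. Let $G_k$ be the finite graph obtained from $\Z^d$ by contracting the complement of $\Lambda_k$ to one vertex and erasing self-loops.

\subsubsection{The two expansions}
The \textbf{loop $O(1)$ model} on $G_k$ gives an even subgraph $\eta$ a probability proportional to $(\tanh\beta)^{|\eta|}$. A \textbf{current} is a family $\mathbf n=(\mathbf n_e)$ of nonnegative integers, which we view as the graph with $\mathbf n_e$ parallel copies of each edge $e$. The \textbf{sourceless random current} on $G_k$ is supported on currents with all degrees even, and gives them probabilities proportional to $\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$.

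The two models on $\Z^d$ are the weak limits as $k\to\infty$, whose existence is recovered in Lemma~\ref{l.coupling}. These wired limits agree with the free ones as a consequence of \cite{Rao}; see \cite[Section~1]{HK}. We do not use this fact.

\subsubsection{The FK--Ising model}
The \textbf{FK--Ising model} on $G_k$ gives a subgraph $\omega$ a probability proportional to $(e^{2\beta}-1)^{|\omega|}2^{c(\omega)}$, where $c(\omega)$ counts the components, including isolated vertices. Let $\omega_k$ be the subgraph of $\Z^d$ that consists of a sample of this measure and all edges with no endpoint in $\Lambda_k$.

We use the following standard facts from \cite[Chapters~4 and~5]{Gri}. The sequence $(\omega_k)$ is stochastically decreasing, so it can be coupled to decrease almost surely to a limit $\omega$. For $\beta<\beta_c$, all clusters of $\omega$ are finite. For $\beta>\beta_c$, there is a unique infinite cluster. This cluster has one end, since otherwise closing finitely many edges would produce two infinite clusters with positive probability, by finite energy. At $\beta=\beta_c$, all clusters are finite by \cite{ADS}.

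\subsection{The expansions as uniform even subgraphs}

Let $(m_e)$ be independent Poisson variables of parameter $2\beta$ conditioned to be positive, independent of $(\omega_k)$. For a subgraph $\xi$ of $\Z^d$, let $\xi^m$ be the graph on the vertex set $\Z^d$ with $m_e$ parallel copies of each edge $e\in\xi$.

The first assertion of the next lemma is due to \cite{GJ} in finite volume; see \cite{ARS} for the limit. The second is a version with multiplicities of the coupling in \cite{LW}, in which the FK--Ising model is obtained by adding independent edges to the current. We include the short proof.

\begin{lemma}\label{l.coupling}
The uniform even subgraph of $\omega$ has the law of the loop $O(1)$ model on $\Z^d$. The edge multiplicities of the uniform even subgraph of $\omega^m$ have the law of the sourceless random current on $\Z^d$.
\end{lemma}

\begin{proof}
We first work on $G_k$. A graph $M$ with $|M|$ edges on a finite vertex set $V$ has $2^{|M|-|V|+c(M)}$ even subgraphs. So a pair $\eta\subseteq\omega$, where $\omega$ is an FK--Ising sample and $\eta$ is its uniform even subgraph, has probability proportional to $y^{|\omega|}$ with $y=(e^{2\beta}-1)/2$. Summing over $\omega\supseteq\eta$ gives a weight proportional to $(y/(1+y))^{|\eta|}=(\tanh\beta)^{|\eta|}$.

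For the current, the multiplicities $M_e=m_e\one\{e\in\omega\}$ have probability proportional to $2^{c(M)}\prod_e(2\beta)^{M_e}/M_e!$. Hence a pair consisting of $M$ and one of its even subgraphs has probability proportional to $\prod_e\beta^{M_e}/M_e!$. An even current $\mathbf n$ thus receives the weight
\[
\prod_e\ \sum_{M_e\geq\mathbf n_e}\binom{M_e}{\mathbf n_e}\frac{\beta^{M_e}}{M_e!}=\prod_e\exp(\beta)\,\frac{\beta^{\mathbf n_e}}{\mathbf n_e!},
\]
as required.

We now let $k\to\infty$. The complement of $\Lambda_k$ is infinite and connected in $\omega_k$. By Lemma~\ref{l.extend}, restriction to the edges of $G_k$ therefore maps $\Omega(\omega_k)$ onto the group of even subgraphs of the FK--Ising sample on $G_k$. So the loop $O(1)$ model on $G_k$ is the restriction of a Haar sample of $\Omega(\omega_k)$. These compact groups decrease to $\Omega(\omega)$. Their Haar measures converge to that of $\Omega(\omega)$, because any subsequential limit is supported on $\Omega(\omega)$ and is invariant under it. Taking expectations proves the first assertion. The same argument for $\Omega(\omega_k^m)\downarrow\Omega(\omega^m)$ proves the second.
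\end{proof}

\subsection{Transience of the infinite cluster}

Measure diameters in the sup-norm. Given $L\geq1$, call $z\in\Z^d$ \textbf{good} if the restriction of $\omega$ to $Lz+\Lambda_L$ has a cluster of diameter at least $L$, and its restriction to $Lz+\Lambda_{4L}$ has exactly one cluster of diameter at least $L$. The following estimate is a consequence of \cite[Theorem~3.1]{Pis}, which holds above the slab threshold, and of the main theorem of \cite{Bod}, which identifies this threshold with $\beta_c$.

\begin{theorem}[\cite{Pis,Bod}]\label{t.coarse}
Let $d\geq3$ and $\beta>\beta_c$. The conditional probability that $0$ is good, given $\omega$ outside $\Lambda_{8L}$, tends to $1$ as $L\to\infty$, uniformly in the conditioning.
\end{theorem}

Transience follows by the usual renormalization argument.

\begin{lemma}\label{l.FK}
For $d\geq3$ and $\beta>\beta_c$, the infinite cluster of $\omega$ is almost surely transient.
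\end{lemma}

\begin{proof}
Call an edge of $\Z^d$ good if both its endpoints are good. By Theorem~\ref{t.coarse}, the conditional probability that an edge is good, given the states of all edges at distance more than $20$ from it, tends to $1$ uniformly as $L\to\infty$. By the domination theorem of \cite{LSS}, for large $L$ the good edges dominate a supercritical Bernoulli bond percolation. For $d\geq3$, the infinite cluster of the latter is transient \cite{GKZ}. Almost surely, the good edges therefore carry a unit flow of finite energy from some vertex to infinity.

For each good $z$, pick a vertex $x_z$ in a cluster of diameter at least $L$ of the restriction of $\omega$ to $Lz+\Lambda_L$. If $zz'$ is a good edge, then $Lz'+\Lambda_L\subseteq Lz+\Lambda_{4L}$, so a path of $\omega$ inside $Lz+\Lambda_{4L}$ joins $x_z$ to $x_{z'}$. Send the flow of $zz'$ along this path. The lengths of these paths, and the number of them using any given edge, are bounded in terms of $L$ and $d$. By the Cauchy--Schwarz inequality, we obtain a unit flow to infinity of finite energy in $\omega$.
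\end{proof}

\subsection{Proof of Result~\ref{resB}}

\begin{theorem}\label{t.ising}
Let $d\geq3$. Consider the loop $O(1)$ model or the sourceless random current on $\Z^d$ at inverse temperature $\beta$, with the uniform pairing. If $\beta>\beta_c$, there are almost surely infinitely many infinite loops, and the origin lies on one of them with positive probability. If $\beta\leq\beta_c$, all loops are almost surely finite.
\end{theorem}

\begin{proof}
By Lemma~\ref{l.coupling}, the model is the uniform even subgraph of $\omega$ or of $\omega^m$. If $\beta\leq\beta_c$, all components of these graphs are finite, and so are all loops.

Let $\beta>\beta_c$. The infinite cluster of $\omega$ has one end, and it is transient by Lemma~\ref{l.FK}. Adding parallel edges preserves both properties, so they also hold for the infinite cluster of $\omega^m$. Given $\omega$ and $m$, the restriction of the model to the infinite cluster is the uniform even subgraph of this cluster. By Theorem~\ref{t.main}, it has infinitely many infinite loops almost surely. The claim about the origin follows from translation invariance.
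\end{proof}

\end{document}
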